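# The free energy of the XXZ chain at all temperatures: a proof of the thermodynamic Bethe ansatz

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the free energy of the spin-½ XXZ chain for every anisotropy, magnetic field and positive temperature. We prove that the Gaudin–Takahashi and Takahashi–Suzuki equations have a unique solution and give the free energy. We prove the same for Klümper's equations in the repulsive massless regime with a field. At low temperature we obtain the $c=1$ term predicted by conformal field theory. The key step is a positivity property of the quantum Wronskian, which confines the Bethe roots of the dominant state of the quantum transfer matrix at all temperatures.

## 1. Introduction

Let
$$H_L=J\sum_{k=1}^{L}\big(\sigma^x_k\sigma^x_{k+1}+\sigma^y_k\sigma^y_{k+1}+\Delta(\sigma^z_k\sigma^z_{k+1}-1)\big)-\frac h2\sum_{k=1}^L\sigma_k^z,\qquad f=-\lim_{L\to\infty}\frac TL\log\operatorname{tr}e^{-H_L/T}.$$
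The limit does not depend on boundary conditions. It is continuous and even in $h$, and invariant under $(J,\Delta)\mapsto(-J,-\Delta)$. So we may assume $\Delta>-1$, $J\neq0$ and $h\ge0$. Put $\beta=1/T$ and $\kappa=e^{\beta h/2}$.

**Previous results.** In 1971–72 Gaudin [4], Takahashi [5] and Takahashi–Suzuki [6] proposed the thermodynamic Bethe ansatz (TBA) equations for $f$. Their derivation uses the string hypothesis, which is false in its strict form.

Suzuki [7] and Koma [8] reduced the problem to the largest eigenvalue of a quantum transfer matrix. Klümper [9] and Destri–de Vega [10] derived nonlinear integral equations for this eigenvalue, and the TBA equations were rederived from it in [11, 12]. These derivations assume a location of roots and zeros that was supported by numerics.

To my knowledge, the best rigorous results for the interacting chain are the following two.

* Göhmann, Goomanee, Kozlowski and Suzuki [3] proved the integral-equation formula for $f$ at sufficiently **high** temperature.
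* Faulmann, Göhmann and Kozlowski [2], building on their study of the dressed energy [1], treated sufficiently **low** temperature in the massless regime with a field. Their result on $f$ is conditional on two conjectures: that the dominant eigenvalue is non-degenerate, and that the Trotter and thermodynamic limits commute.

A TBA formula had been proved for the delta Bose gas, which has no strings [13]. Unique solvability of certain finite TBA systems was proved in [14].

**What is new.** We remove the restriction on the temperature and prove the TBA formula itself, for all $\Delta$ and $h$. We also prove the two conjectures just mentioned, and the low-temperature law. Subdominant eigenvalues, and hence correlation lengths, are not treated.

**Sources of the method.** We use quantum Wronskians [16], with a pair of complex conjugate $Q$-functions as in [17], and a continuity argument in the spirit of Yang and Yang [18]. The functional relations in Section 5 are those of [11], indexed by the Euclidean algorithm. The new ingredients are the confinement of the roots (Proposition 7), the bound that gives all zero-free strips at once (Lemma 8), and a comparison principle (Lemma 10).

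## 2. Results

### Notation

| | $\Delta$ | $[z]$ | $\langle y\rangle=[iy]/i$ | $\zeta(z)$ |
|---|---|---|---|---|
| $\Delta<1$ | $\cos\gamma$, $0<\gamma<\pi$ | $\sinh z$ | $\sin y$ | $\coth z$ |
| $\Delta=1$ | (put $\gamma=1$) | $z$ | $y$ | $1/z$ |
| $\Delta>1$ | $\cosh\gamma$, $\gamma>0$ | $\sin z$ | $\sinh y$ | $\cot z$ |

Write $F^{[j]}(z)=F(z+ij\gamma/2)$, $F^\pm=F^{[\pm1]}$ and $F^*(z)=\overline{F(\bar z)}$. Fourier transforms are $\hat F(k)=\int e^{ikx}F(x)\,dx$. Define
$$e(z)=\frac{J\langle\gamma\rangle^2}{[z+i\gamma/2][z-i\gamma/2]}=iJ\langle\gamma\rangle(\zeta^+-\zeta^-).\tag{1}$$

The coordinate $\zeta$ identifies the $z$-plane, modulo the period of $\zeta$ and with its ends added, with the Riemann sphere. In the three cases the ends are $\pm\infty$, $\infty$ and $\pm i\infty$. We use four subsets of this sphere.

* $C$ is the circle where $\zeta$ is real or infinite. It consists of $\mathbb R$, of $\mathbb R+i\pi/2$ if $\Delta<1$, and of the ends if $\Delta\le1$.
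* $U$ is the open disc bounded by $C$ given by $0<\operatorname{Im}z<\pi/2$ if $\Delta<1$, and by $\operatorname{Im}z>0$ otherwise.
* $\Sigma$ is the closure of $U+i\gamma/2$. It is a closed disc with boundary $C+i\gamma/2$, and it does not contain $z=0$.
* $\Omega$ is $\{0<\operatorname{Im}z<\gamma/2\}$ if $J>0$. If $J<0$, it is $\{-(\pi-\gamma)/2<\operatorname{Im}z<0\}$ for $\Delta<1$, and the disc $\{\operatorname{Im}z<0\}$ for $\Delta\ge1$.

Call $p$ **admissible** if it is an entire function of $\zeta$ with no zeros on $\Sigma$.

### One equation for all parameters

**Theorem 1.** *Let $T>0$ and $h>0$. Up to a constant phase, there is exactly one admissible $p$ with*
$$\kappa\,|p(x+i\gamma/2)|^2-\kappa^{-1}|p(x-i\gamma/2)|^2=(\kappa-\kappa^{-1})\,e^{-\beta e(x)},\qquad x\in\mathbb R.\tag{2}$$
*The free energy is*
$$f=-2J\Delta-T\log\frac{\kappa^2|p(i\gamma)|^2-\kappa^{-2}|p(-i\gamma)|^2}{\kappa-\kappa^{-1}}.\tag{3}$$
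*All zeros of $p$ lie in $\Omega$. On $U$ we have $|p^*|\ge|p|$ if $J>0$, and $|p^*|\le|p|$ if $J<0$.*

By analytic continuation, (2) holds on all of $C$. For $|\Delta|<1$ the substitution $(J,\gamma,p)\mapsto(-J,\pi-\gamma,p^*)$ exchanges the two lines of $C$ and preserves the theorem. **We therefore assume $\Delta\ge0$, with $J$ of either sign**, except in Theorem 4(a) and its proof.

### The TBA equations

A *label* is a pair $v=(j(v),\delta(v))\in\mathbb Z\times\mathbb R$. Put $w_0=(1,\gamma)$. Put $v_0=(1,\gamma-\pi)$ if $\Delta<1$, and $v_0=w_0$ otherwise. For $n\ge0$, let $\chi_n=1$ if $|\delta(v_n)|<|\delta(w_n)|$ and $\chi_n=0$ otherwise, and set
$$v_{n+1}=v_n+w_n,\qquad w_{n+1}=\begin{cases}w_n,&\chi_n=0,\\ v_n,&\chi_n=1,\end{cases}\qquad r_n=|\delta(w_n)|,\qquad \ell_n=j(v_n-w_n).$$
For $\Delta\ge1$ we simply have $\chi_n=0$, $r_n=\gamma$ and $\ell_n=n$. For $\Delta<1$ this is the subtractive Euclidean algorithm for $\gamma/\pi$, and the $\ell_n$ are the Takahashi–Suzuki string lengths.

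Define finite positive measures on $\mathbb R$ by
$$\hat s_n(k)=\frac1{2\cosh(r_nk/2)},\qquad \hat d_n(k)=\frac{\cosh((r_n-r_{n+1})k/2)}{2\cosh(r_nk/2)\cosh(r_{n+1}k/2)}.$$
In particular $s(x):=s_1(x)=1/(2\gamma\cosh(\pi x/\gamma))$. Let $L_0$ be $-4\pi\beta J\langle\gamma\rangle$ times the Dirac mass at $0$, repeated with period $\pi$ if $\Delta>1$. Put
$$e_0=-2J\Delta+2\int_{\mathbb R}s(x)\operatorname{Re}e(x+i\gamma)\,dx.$$

**Theorem 2.** *Let $T>0$ and $h\ge0$. With $L_n=\log(1+\eta_n)$ for $n\ge1$, the system*
$$\log\eta_n=(-1)^{\chi_{n-1}}s_n*L_{n-1}+s_{n+1}*L_{n+1}+\chi_n\,d_n*L_n,\qquad n\ge1,\tag{4}$$
*has exactly one solution such that each $\log\eta_n$ is real, bounded and continuous, and $L_n/\ell_n\to\beta h$ uniformly. Moreover*
$$f=e_0-T\int_{\mathbb R}s(x)\log(1+\eta_1(x))\,dx.\tag{5}$$

For $\Delta\ge1$ these are the Gaudin–Takahashi equations, for the antiferromagnet and the ferromagnet. For $\Delta<1$ they are the Takahashi–Suzuki equations in infinite form. If $\gamma/\pi$ is rational, then $r_n=0$ for large $n$, so all but finitely many of the equations are algebraic.

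### Klümper's equations

For $0<\gamma<\pi/2$ let
$$\hat R(k)=\frac{\sinh((\pi/2-\gamma)k)}{2\cosh(\gamma k/2)\sinh((\pi-\gamma)k/2)},\qquad \hat R_\pm(k)=e^{\pm\gamma k}\hat R(k).$$
These bounded multipliers act on $\mathbb C+L^2(\mathbb R)$, and on constants they act by $\hat R(0)$. We write $\operatorname{Log}$ for the principal logarithm.

**Theorem 3.** *Let $0<\Delta<1$ and $J,h,T>0$. Put $D_\pm=\pm\frac{\pi\beta h}{2(\pi-\gamma)}-4\pi\beta J\sin\gamma\;s$. The system*
$$\begin{aligned}\log\mathfrak b&=D_++R*\operatorname{Log}(1+\mathfrak b)-R_+*\operatorname{Log}(1+\tilde{\mathfrak b}),\\ \log\tilde{\mathfrak b}&=D_-+R*\operatorname{Log}(1+\tilde{\mathfrak b})-R_-*\operatorname{Log}(1+\mathfrak b)\end{aligned}\tag{6}$$
*has exactly one solution with $\log\mathfrak b-\beta h$ and $\log\tilde{\mathfrak b}+\beta h$ in $L^2$, and $\operatorname{Re}\mathfrak b,\operatorname{Re}\tilde{\mathfrak b}\ge-\frac12$. It satisfies $(1+\mathfrak b)(1+\tilde{\mathfrak b})=1+\eta_1$, so it gives $f$ through (5).*

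### Low temperature

For $0<y<\pi$ put $K_y(x)=\sin2y\,/\,\big(2\pi(\sinh^2x+\sin^2y)\big)$. Then $\|K_y\|_1=|1-2y/\pi|<1$.

Let $J>0$, $|\Delta|<1$ and $0<h<4J(1+\Delta)$. The dressed energy $\varepsilon$ is the unique bounded solution of
$$\varepsilon=h-2e+K_\gamma*\max(-\varepsilon,0).\tag{7}$$
It has two real zeros $\pm Q_F$ (see Section 9). Define the root density $\rho$ by $\rho+K_\gamma*(\mathbf 1_{[-Q_F,Q_F]}\rho)=K_{\gamma/2}$, and the Fermi velocity by $v_F=\varepsilon'(Q_F)/(2\pi\rho(Q_F))$.

**Theorem 4.** *(a) In this regime, as $T\to0$,*
$$f=-\frac h2+\int_{-Q_F}^{Q_F}K_{\gamma/2}\,\varepsilon\,dx-\frac{\pi T^2}{6v_F}+O(T^3).$$
*If $0<\Delta<1$, then $\operatorname{Re}\varepsilon(z-i\gamma/2)=O(T^2)$ uniformly over the zeros $z$ of $p$.*

*(b) For the Heisenberg antiferromagnet ($\Delta=1$, $J>0$, $h=0$),*
$$f=-4J\log2-\frac{T^2}{12J}+o(T^2).$$

Both expansions are the $c=1$ prediction of [19]. The zeros of $p$ are the mirror images of the dominant Bethe roots in the Trotter limit. So (a) also proves that these roots approach the curve $\operatorname{Re}\varepsilon=0$ studied in [1].

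## 3. The quantum transfer matrix

Put $u=\beta J\langle\gamma\rangle/N$, with $N$ so large that $|u|<\gamma/2$. Put $\theta=\gamma/2-u$ and $\theta_n=(-1)^n\theta$. For $\sigma,\sigma'\in\{0,1\}^{2N}$ define
$$\mathbf t(z)_{\sigma'\sigma}=\sum_{\alpha_0,\dots,\alpha_{2N}\in\{0,1\},\ \alpha_{2N}=\alpha_0}\kappa^{1-2\alpha_0}\prod_{n=1}^{2N}\omega_n(\alpha_{n-1},\sigma_n;\alpha_n,\sigma'_n).$$
The weight $\omega_n$ vanishes unless $\alpha_{n-1}+\sigma_n=\alpha_n+\sigma_n'$. In that case it equals

* $[z-i\theta_n+i\gamma/2]$ if all four values agree (type $a$);
* $[z-i\theta_n-i\gamma/2]$ if $\alpha_{n-1}=\alpha_n\ne\sigma_n$ (type $b$);
* $[i\gamma]$ if $\alpha_{n-1}\ne\alpha_n$ (type $c$).

The matrices $\mathbf t(z)$ commute and preserve $\sum\sigma_n$. The *central sector* is $\sum\sigma_n=N$. Put $\varphi(z)=([z+i\theta][z-i\theta])^N$.

For real $y$ with $|y|<|u|$, let $W(y)$ be the matrix obtained from $\mathbf t(iy)$ by replacing each weight with its modulus. Its weights $(a,b,c)$ are
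$$\big(\langle\gamma-u+y\rangle,\ |\langle u-y\rangle|,\ \langle\gamma\rangle\big)\ \ (n\text{ odd}),\qquad \big(|\langle u+y\rangle|,\ \langle\gamma-u-y\rangle,\ \langle\gamma\rangle\big)\ \ (n\text{ even}).\tag{8}$$
The diagonal entries of $W(y)$ are positive, and so are the entries that exchange two neighbours. Hence $W(y)$ is primitive on each sector.

On the central sector, $\mathbf t(iy)=GW(y)G$ with $G=(-1)^{\sum_{n\text{ even}}\sigma_n}$. To see this, compute the sign of a configuration.

* If $u>0$, the sign is $(-1)^{N+\#b}$, and vertex $n$ has type $b$ exactly when $\alpha_{n-1}+\sigma_n'$ is odd.
* If $u<0$, the sign is $-1$ raised to the number of type-$c$ vertices at even sites.

In both cases it equals $(-1)^{\sum_{n=1}^{2N}\alpha_n}=G(\sigma)G(\sigma')$.

The Perron vector of $W(0)$ in the central sector therefore gives a joint eigenvector of all $\mathbf t(z)$. Call its eigenvalue $\Lambda(z)=\Lambda_N(z)$. It depends continuously on $\kappa$, and $\Lambda(iy)$ is the Perron eigenvalue of $W(y)$ in that sector.

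**Proposition 5.** *For all $T>0$ and $h\ge0$, the eigenvalue $\Lambda(0)$ of $\mathbf t(0)$ is simple and strictly exceeds the modulus of every other eigenvalue. Moreover $\Lambda^*=\Lambda$, and*
$$-\beta f=\lim_{N\to\infty}\log\frac{\Lambda_N(0)}{\langle\gamma-u\rangle^{2N}}.\tag{9}$$

*Proof.* **Reality.** The substitution $(\sigma,\sigma')\mapsto(1-\sigma',1-\sigma)$ exchanges types $a$ and $b$. By (8), following it with a shift by one site turns $W(y)$ into $W(-y)$, except for the position of the factor $\kappa^{1-2\alpha_0}$. Moving that factor is a diagonal similarity. So $\Lambda(iy)=\Lambda(-iy)\in\mathbb R$ for small $y$, which gives $\Lambda^*=\Lambda$.

**Dominance.** Regard $W(0)$ as a column of a lattice with $2N$ rows. Flip the variables on the even rows and reverse the direction of those rows. By (8), all vertices then have the same weights.

Let $\tau_\vartheta$ be the transfer matrix of one odd row of $L$ vertices, closed periodically with twist $e^{i\vartheta\sigma^z}$. With the same twist in the unflipped variables, an even row gives $\tau_\vartheta^\dagger$. Let $W_m$ be the block of $W(0)$ with total $\sigma^z$ equal to $2m$. Summing by columns and by rows gives
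$$\sum_m e^{2im\vartheta}\operatorname{tr}W_m^L=\operatorname{tr}\big[(\tau_\vartheta^\dagger\tau_\vartheta)^N\kappa^{\sum\sigma^z_k}\big]\ge0.$$
Let $I$ be the set of $m$ for which $W_m$ has the largest Perron eigenvalue. Letting $L\to\infty$ shows that $\sum_{m\in I}e^{2im\vartheta}\ge0$ for all $\vartheta$. The constant term of a nonzero nonnegative trigonometric polynomial strictly exceeds the modulus of every other coefficient. Hence $I=\{0\}$. Since $W(0)$ dominates $\mathbf t(0)$ entrywise, the first claim follows.

**The limit.** Let $\check R$ be the two-spin matrix that equals $1$ on parallel spins and
$$\frac1{\langle\gamma-u\rangle}\begin{pmatrix}\langle\gamma\rangle&|\langle u\rangle|\\ |\langle u\rangle|&\langle\gamma\rangle\end{pmatrix}$$
on antiparallel spins. Then
$$\check R=1-\tfrac{\beta}{2N}\big(-|J|(\sigma^x\sigma^x+\sigma^y\sigma^y)+J\Delta(\sigma^z\sigma^z-1)\big)+O(N^{-2}).$$
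Put $V=\check R_{L-1,L}\cdots\check R_{12}$ and $Z_{L,N}=\operatorname{tr}[(V^{\mathsf T}V)^N\kappa^{\sum\sigma_k^z}]$. For fixed $L$, this tends to the partition function of the open chain, where the sign of the $xy$ term is irrelevant.

Each factor $V$ is an odd row of $L-1$ vertices, entered at spin $1$ and left at spin $L$. Each factor $V^{\mathsf T}$ is an even row. Consecutive rows are joined at their ends. Therefore
$$Z_{L,N}=\big\langle l,\ (W(0)/\langle\gamma-u\rangle^{2N})^{L-1}\,l'\big\rangle,$$
where $l,l'$ are nonzero nonnegative vectors independent of $L$. They lie in the central sector, because each join pairs a flipped row with an unflipped one. By primitivity, $L^{-1}\log Z_{L,N}$ tends to the logarithm in (9) as $L\to\infty$.

It remains to show that this convergence is uniform in $N$. Write $V=X\check R_{k,k+1}Y$. Conjugation by $\check R_{j,j+1}$ is $1+\mathcal D_j$, where $\|\mathcal D_j\|\le\frac12$ for large $N$, and $\mathcal D_j$ annihilates operators supported on sites $<j$. For $A$ supported on sites $k,k+1$ it follows that
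$$XAX^{-1}=A+\mathcal D_{k+1}A+\mathcal D_{k+2}\mathcal D_{k+1}A+\cdots,$$
which has norm at most $2\|A\|$. So $V=(1+O(1/N))XY$, uniformly in $L$ and $k$.

Now $Z_{L,N}$ is the $2N$-th power of the Schatten $2N$-norm of $V\kappa^{\sum\sigma^z_k/2N}$. Hence
$$|\log Z_{L,N}-\log Z_{k,N}-\log Z_{L-k,N}|\le c$$
with $c$ independent of $L,k,N$. So $L^{-1}\log Z_{L,N}$ is within $c/L$ of its limit, and (9) follows. ∎

## 4. Confinement of the Bethe roots

Let $\mathcal P_N$ be the space of functions $[z]^Np$, where $p$ is a polynomial in $\zeta$ of degree at most $N$. It is stable under shifts and under $*$. A nonzero element has $N$ zeros on the sphere, counting $z=0$ with multiplicity $N-\deg p$.

We use the theorem of Tarasov and Varchenko [15]: *in the rational and trigonometric six-vertex models with generic parameters, Bethe vectors form a basis of each sector.* The eigenvalue of a Bethe vector with roots $z_1,\dots,z_N$ satisfies Baxter's equation
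$$\Lambda Q=\kappa\varphi^+Q^{[-2]}+\kappa^{-1}\varphi^-Q^{[2]},\tag{10}$$
where $Q=\prod_k[z-z_k]$ and $\varphi=\prod_n[z-i\theta_n]$.

**Lemma 6.** *For every $\kappa>1$ there is a nonzero $P\in\mathcal P_N$ with*
$$\Lambda P=\kappa\varphi^-P^{[2]}+\kappa^{-1}\varphi^+P^{[-2]}.\tag{11}$$
*For any such $P$, with $Q=P^*$, there is a real constant $c$ such that*
$$\kappa P^+Q^--\kappa^{-1}P^-Q^+=c\,\varphi.\tag{12}$$

*Proof.* The simple eigenvalue $\Lambda(0)$ and its eigenvector persist under small changes of $\gamma,\theta_n,\kappa$. For generic nearby parameters the eigenvector is a Bethe vector. Normalise its $Q$ and take a limit. This gives a nonzero solution of (10) in $\mathcal P_N$. Since $\Lambda^*=\Lambda$, applying $*$ turns (10) into (11) and conversely.

Let $F$ be the left side of (12). Eliminating $\Lambda$ between (10) and (11) gives $\varphi^-F^+=\varphi^+F^-$. So $F/\varphi$ is an $i\gamma$-periodic rational function of $\zeta$, with possible poles only at $z=\pm i\theta$. It is regular at $\pm i(\theta-\gamma)$, because $0<|u|<\gamma/2$. By periodicity it has no poles, so it is constant. It is real on $\mathbb R$. ∎

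**Proposition 7.** *For every $T>0$ and $h>0$ we have $c>0$, and all $N$ zeros of $P$ lie in $\Omega$. In particular, for $J>0$ the dominant Bethe roots, which are the zeros of $Q$, satisfy $-\gamma/2<\operatorname{Im}z<0$.*

*Proof.* Fix $u$. Let $\mathcal S$ be the set of pairs $(\kappa,P)$ satisfying (11), with $\kappa>1$ and $P\ne0$ taken up to scalars. The projection $\mathcal S\to(1,\infty)$ is proper and onto, and its fibres are projective spaces. So $\mathcal S$ is connected.

Let $\mathcal S_0$ be the subset where the conclusion holds. It is open. We show that it is nonempty and closed.

*Nonempty.* As $\kappa\to\infty$, the matrix $W(y)/\kappa$ tends to its part with $\alpha_0=0$. That part is triangular, because $\sum_{m\le n}(\sigma_m-\sigma'_m)=\alpha_n\ge0$. For small $y$, its largest diagonal entry belongs to an alternating configuration and equals $(\langle\gamma-u+y\rangle\langle\gamma-u-y\rangle)^N$. Since $\Lambda$ lies in a fixed finite-dimensional space of entire functions,
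$$\Lambda(z)/\kappa\to([z+i\gamma-iu][z-i\gamma+iu])^N.$$
By (11), every limit $P_\infty$ of normalised solutions makes $P_\infty/[z-iu]^N$ an $i\gamma$-periodic function. This function has at most one pole on the sphere, so it is constant. Thus all zeros tend to $iu\in\Omega$, and $c/\kappa$ has a positive limit.

*Closed.* At a limit point of $\mathcal S_0$, we have $c\ge0$ and the zeros lie in the closure of $\Omega$.

Suppose $c=0$. Then $B=Q/P$ satisfies $B^+=\kappa^2B^-$. If $\Delta\le1$, however, $|B^+/B^-|\to1$ as $z\to+\infty$. If $\Delta>1$, then $B$ is holomorphic at the end $i\infty$, so $|B^+/B^-|$ has a limit at most $1$ there. Both contradict $\kappa>1$. So $c>0$.

Put $p=P/[z]^N$ and
$$\Phi_N(z)=\frac{\varphi(z)}{([z+i\gamma/2][z-i\gamma/2])^N}.$$
This function is positive on $C$. For $x\in C$, equation (12) reads
$$\kappa|p(x+i\gamma/2)|^2=\kappa^{-1}|p(x-i\gamma/2)|^2+c\,\Phi_N(x)>0.\tag{13}$$
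So $P$ has no zero on $\partial\Sigma$.

A real zero $x$ of $P$ would also be a zero of $Q$. Then (12) would give $\varphi(x+i\gamma/2)=0$, which is false. Since $\partial\Omega\subset\mathbb R\cup\partial\Sigma$, the limit point lies in $\mathcal S_0$. ∎

Scale $P$ so that $c=\kappa-\kappa^{-1}$, and put $p_N=P/[z]^N$. This function is admissible.

## 5. Zero-free strips and a comparison principle

Fix $\kappa>1$. For admissible $p$, put $q=p^*$ and
$$\Phi=\frac{\kappa p^+q^--\kappa^{-1}p^-q^+}{\kappa-\kappa^{-1}},\qquad t=\frac{\kappa^2p^{[2]}q^{[-2]}-\kappa^{-2}p^{[-2]}q^{[2]}}{\kappa-\kappa^{-1}}.$$
Direct expansion gives
$$t\,p=\kappa\,\Phi^-p^{[2]}+\kappa^{-1}\Phi^+p^{[-2]}.\tag{14}$$
Equation (2) says that $\Phi=e^{-\beta e}$. For $p=p_N$ we have $\Phi=\Phi_N$, and comparing (14) with (11) gives
$$\Lambda(z)=([z+i\gamma][z-i\gamma])^N\,t(z).\tag{15}$$

Put $o=i\pi/2$ if $\Delta<1$, and $o=0$ otherwise. For a label $v=(j,\delta)$ define
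$$t_v(z)=\frac{\kappa^jp(z+o+\frac{i\delta}2)\,q(z+o-\frac{i\delta}2)-\kappa^{-j}p(z+o-\frac{i\delta}2)\,q(z+o+\frac{i\delta}2)}{\kappa-\kappa^{-1}}.$$
Then $t_v^*=t_v$, $t_{v_0}=\Phi$, $t_{w_0}=\Phi(\cdot+o)$ and $t_{v_1}=t$.

Apply the Plücker relation to the four vectors
$$\big(\kappa^{j(a)/2}p,\ \kappa^{-j(a)/2}q\big)\big(x+o+\tfrac i2\delta(a)\big),\qquad a=\pm v\pm w.$$
For real $x$ it gives
$$\big|t_v(x+\tfrac i2\delta(w))\big|^2=t_{v+w}(x)\,t_{v-w}(x)+\big|t_w(x+\tfrac i2\delta(v))\big|^2.\tag{16}$$

We use (16) for $(v,w)=(v_n,w_n)$ with $n\ge1$. For $\Delta<1$, induction gives $\delta(v_n)\delta(w_n)\le0$. The following facts follow from this and from the recursion.

* **(L1)** The label $v_n-w_n$ is the member of $\{v_{n-1},w_{n-1}\}$ that was not kept as $w_n$. Each term of the list $w_0,v_0,v_1,\dots$ is dropped at most once, so $\ell_n\to\infty$.
* **(L2)** All labels in the list have $\gamma-\pi\le\delta\le\gamma$ if $\Delta<1$, and $\delta\ge\gamma$ otherwise.
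* **(L3)** If $w_n=v_m$ with $m\ge1$, then $|\delta(v_n)|\le r_m$. If $w_n=w_0$, then $o+\frac i2\delta(v_n)=\frac i2(n+1)\gamma$, and $(n+1)\gamma\le\pi$ when $\Delta<1$.

Put $S_n=\{|\operatorname{Im}z|\le r_n/2\}$. Let $\Gamma=\mathbb R\cup\{\gamma\le\operatorname{Im}z\le\pi/2\}$ if $\Delta<1$, and $\Gamma=\mathbb R\cup\{\operatorname{Im}z\ge\gamma\}$ otherwise. By (L3), the relations (16) evaluate $t_{v_m}$, for $m\ge1$, only on $S_m$, and they evaluate $\Phi$ only on $\Gamma$.

**Lemma 8.** *Let $p$ be admissible with $\Phi>0$ on $C$. Then*
$$|q|\le\kappa|p|\quad\text{on }\Sigma.\tag{17}$$
*For $n\ge1$, the function $t_{v_n}$ is holomorphic and zero-free on $S_n$, and positive on $\mathbb R$. Uniformly in $n$ and on $S_n$,*
$$\log|t_{v_n}|=j(v_n)\log\kappa+O(1).$$

*Proof.* Positivity of $\Phi$ on $C$ says that $B=q/p$ satisfies $|B|<\kappa$ on $\partial\Sigma$. The maximum principle gives (17).

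Let $z\in S_n$ and $v_n=(j,\delta)$. By (L2) applied to $v_n\pm w_n$, both $z_1=z+o+i\delta/2$ and $z_2=\bar z+o+i\delta/2$ lie in $\Sigma$. We have
$$(\kappa-\kappa^{-1})\,t_{v_n}(z)=\kappa^j\,p(z_1)\overline{p(z_2)}\,\big(1-\kappa^{-2j}B(z_1)\overline{B(z_2)}\big).\tag{18}$$
Since $j\ge2$, the last factor is within $\kappa^{-2}$ of $1$. Finally, $\log|p|$ is bounded on the compact set $\Sigma$. ∎

In particular, by (15), the dominant eigenvalue $\Lambda(z)$ has no zeros in $|\operatorname{Im}z|\le\gamma/2$.

**Lemma 9.** *Let $M$ be a real function on the labels with $M(v_0),M(w_0)\le0$ and*
$$M(v_n)\le\max\big\{M(w_n),\ \tfrac12\big(M(v_{n+1})+M(v_n-w_n)\big)\big\},\qquad n\ge1.\tag{19}$$
*If $\lambda\ge0$ and $\limsup M(v_n)/j(v_n)\le\lambda$, then $M(v_n)\le\lambda j(v_n)$ for all $n$.*

*Proof.* Suppose the ratio $\mu=M(v_n)/j(v_n)$ exceeds $\lambda$ and is at least as large as the ratios of all earlier labels. Then $M(w_n)\le\mu j(w_n)<M(v_n)$. So (19) gives
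$$M(v_{n+1})\ge2\mu j(v_n)-\mu j(v_n-w_n)=\mu j(v_{n+1}).$$
Hence, from the first ratio exceeding $\lambda$ onwards, the ratios never decrease. This contradicts the hypothesis. ∎

**Lemma 10 (comparison).** *Let $p$ and $\tilde p$ be as in Lemma 8, with the same $\kappa$. Suppose $\Phi,\tilde\Phi$ have no zeros on $\Gamma$, and $\big|\log|\Phi/\tilde\Phi|\big|\le m$ there. Then $\big|\log|t_{v_n}/\tilde t_{v_n}|\big|\le m$ on $S_n$ for all $n\ge1$.*

*Proof.* Put $M(v_n)=\sup_{S_n}\big|\log|t_{v_n}/\tilde t_{v_n}|\big|-m$ and $M(v_0)=M(w_0)=0$. The function $\log|t_{v_n}/\tilde t_{v_n}|$ is bounded, harmonic and even in $\operatorname{Im}z$. So the supremum may be taken over one boundary line of $S_n$.

On that line (16) applies. A ratio of sums of two positive terms lies between the ratios of the terms, which gives (19). By Lemma 8, $M$ is bounded. Apply Lemma 9 with $\lambda=0$. ∎

## 6. Proof of Theorem 1

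**Uniform bounds.** We have $\Phi_N\to e^{-\beta e}$ uniformly on compact subsets of the sphere that avoid $\pm i\gamma/2$. In particular the convergence is uniform on $C$ and on $\Gamma$. Below, $c_1,c_2>0$ do not depend on $N$.

By (13) and the minimum principle, $|p_N|\ge c_1$ on $\Sigma$. Apply Lemma 10 to $p_N$ and $\tilde p=1$. It shows that the functions $t$ belonging to $p_N$ are uniformly bounded on $S_1$. By (18), $|p_N|\le c_2$ for $\gamma/2\le\operatorname{Im}z\le3\gamma/2$. By (17), $|p_N|\le\kappa c_2$ on the mirror image of this strip.

**Compactness.** This step is the classical argument of Lindwart and Pólya. By Proposition 7, the zeros $\zeta_k$ of the polynomial $p_N$ lie on one side of the real $\zeta$-axis. In particular $p_N$ satisfies the last inequality of Theorem 1.

Take $z_0=-3i\gamma/4$ if $J>0$, and $z_0=3i\gamma/4$ if $J<0$. Then $\zeta_0=\zeta(z_0)$ lies on the other side of the axis, $|p_N(z_0)|\ge c_1$, and $p_N$ is uniformly bounded near $z_0$. So the logarithmic derivative $A=\sum_k(\zeta_0-\zeta_k)^{-1}$ is uniformly bounded. The imaginary parts of its terms all have the same sign, so
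$$\sum_k|\zeta_0-\zeta_k|^{-2}\le|A|/|\operatorname{Im}\zeta_0|.$$
The inequality $|1+x|\le\exp(\operatorname{Re}x+|x|^2/2)$ now gives
$$|p_N|\le|p_N(z_0)|\exp\Big(|A||\zeta-\zeta_0|+\frac{|A||\zeta-\zeta_0|^2}{2|\operatorname{Im}\zeta_0|}\Big).$$
So a subsequence converges locally uniformly to an entire function $p$ of $\zeta$.

**Properties of the limit.** The limit satisfies $|p|\ge c_1$ on $\Sigma$, equation (2), and the stated inequality on $U$. By Hurwitz's theorem its zeros lie in the closure of $\Omega$. A real zero $x$ would force $e^{-\beta e}$ to vanish at $x+i\gamma/2$. So the zeros lie in $\Omega$.

Since $(\langle\gamma\rangle/\langle\gamma-u\rangle)^{2N}\to e^{2\beta J\Delta}$, equations (9) and (15) give $-\beta f=2\beta J\Delta+\log t(0)$. This is (3).

**Uniqueness.** Let $p$ and $\tilde p$ be two admissible solutions. Lemma 10 with $m=0$ gives $t=\tilde t$ on $\mathbb R$, hence everywhere. By (14), the function $D=(p^+\tilde p^--p^-\tilde p^+)/\Phi$ satisfies $D^+=\kappa^{-2}D^-$.

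The function $D$ is holomorphic at the ends. If $D\not\equiv0$, then $|D^+/D^-|$ tends to $1$ at $+\infty$ when $\Delta\le1$, and to a limit at least $1$ at $-i\infty$ when $\Delta>1$. This is a contradiction, so $D=0$.

Thus $\tilde p/p$ is $i\gamma$-periodic. It is bounded on $\Sigma$, and the translates of $\Sigma$ by $i\gamma\mathbb Z$ cover all finite $z$. So it is constant, and (2) shows that the constant has modulus one. ∎

By uniqueness, the whole sequence $p_N$ converges to $p$ after a choice of phases.

## 7. Proof of Theorem 2

Put $\psi_{v_0}=-\beta\operatorname{Re}e$ and $\psi_{w_0}=-\beta\operatorname{Re}e(\cdot+o)$. A *harmonic family* consists of these two functions together with functions $\psi_{v_n}$ for $n\ge1$. Each $\psi_{v_n}$ is real, bounded and continuous on $S_n$, harmonic inside, and even in $\operatorname{Im}z$. For $(v,w)=(v_n,w_n)$ and $n\ge1$ define
$$\begin{aligned}A_n(x)&=2\psi_v(x+\tfrac i2\delta(w))-2\psi_w(x+\tfrac i2\delta(v)),\\ Y_n(x)&=\psi_{v+w}(x)+\psi_{v-w}(x)-2\psi_w(x+\tfrac i2\delta(v)).\end{aligned}$$
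Put $A_0=L_0$.

**Lemma 11.** *Every harmonic family satisfies*
$$Y_n=(-1)^{\chi_{n-1}}s_n*A_{n-1}+s_{n+1}*A_{n+1}+\chi_n\,d_n*A_n.$$

*Proof.* Both sides are linear in $\beta$ and the boundary values of the $\psi_{v_m}$. They depend on those boundary values through convolution with finite measures. So it suffices to check the identity on Fourier transforms. Put $\mathsf a=2\pi\beta J\langle\gamma\rangle$.

*Case $\Delta<1$.* Let $\tau_v$ be the transform of $\psi_v|_{\mathbb R}$. Put $c_v=2\cosh(k\delta(v)/2)$ and $\{v,w\}=c_w\tau_v-c_v\tau_w$. Then $\hat A_n=\{v_n,w_n\}$ for $n\ge1$.

This also holds for $n=0$. Indeed,
$$e=2\pi J\sin\gamma\,K_{\gamma/2},\qquad e(\cdot+o)=-2\pi J\sin\gamma\,K_{(\pi-\gamma)/2},\qquad \hat K_y=\frac{\sinh((\pi/2-y)k)}{\sinh(\pi k/2)}.$$
Hence
$$\tau_v=\mathsf a\,\frac{\sinh(k\delta(v)/2)}{\sinh(\pi k/2)}\qquad(v=v_0,w_0),\tag{20}$$
and so $\{v_0,w_0\}=-2\mathsf a=\hat L_0$.

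Let $(v,w)=(v_n,w_n)$. Since $c_vc_w=c_{v+w}+c_{v-w}$, we have
$$c_w\hat Y_n=\{v-w,w\}+\{v+w,w\}.$$
The first term equals $(-1)^{\chi_{n-1}}\hat A_{n-1}$. If $\chi_n=0$, the second equals $\hat A_{n+1}$. If $\chi_n=1$, use
$$c_v\{v+w,w\}=c_w\{v+w,v\}+c_{v+w}\{v,w\}=c_w\hat A_{n+1}+c_{v+w}\hat A_n.$$
This proves the identity.

*Case $\Delta\ge1$.* The same computation covers the contribution of the $\psi_{v_m}$ with $m\ge1$. It remains to treat the family in which these vanish.

For $\Delta=1$ put $\xi=e^{-\gamma|k|/2}$. By (1), $\hat A_n=\mathsf a(\xi^{n+2}-\xi^n)$ for $n\ge1$. Also $\hat Y_n=\hat A_n$ for $n\ge2$, and $\hat Y_1=\hat A_1-\mathsf a\xi$. With $\hat A_0=-2\mathsf a$, this gives $(\xi+\xi^{-1})\hat Y_n=\hat A_{n-1}+\hat A_{n+1}$, as required. For $\Delta>1$ the same formulas hold for the Fourier coefficients at $k\in2\mathbb Z$. ∎

**Existence for $h>0$.** Take $p$ from Theorem 1 and put $\psi_v=\log|t_v|$. By Lemma 8 this is a harmonic family. Relation (16) says $e^{A_n}=1+e^{Y_n}$. By Lemma 11, $\eta_n=e^{Y_n}$ solves (4), with $L_n=A_n$.

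Lemma 8 gives $L_n=\ell_n\beta h+O(1)$. The Poisson formula on $S_1$ gives
$$\log t(0)=\int s(x)\big(L_1(x)-2\beta\operatorname{Re}e(x+i\gamma)\big)dx.$$
So (3) becomes (5).

**Uniqueness and stability.** Take any solution of (4). Construct $\psi_{v_1},\psi_{v_2},\dots$ in turn, choosing the boundary values so that $A_n=L_n$. By Lemma 11, $Y_n=\log\eta_n$. So $e^{A_n}=1+e^{Y_n}$, which is (16) with $e^{\psi_v}$ in place of $|t_v|$.

Take two solutions, with fields $h$ and $\tilde h$. Put $M(v_n)=\sup_{S_n}|\psi_{v_n}-\tilde\psi_{v_n}|$ and $M(v_0)=M(w_0)=0$. Inequality (19) holds as in Lemma 10. With $\lambda=\beta|h-\tilde h|/2$, the construction also gives
$$M(v_n)\le M(w_n)+\tfrac12\|L_n-\tilde L_n\|_\infty\le M(w_n)+(\lambda+o(1))\ell_n.$$
Since $j(v_n)=j(w_n)+\ell_n$, induction shows that $M-\lambda'j$ is bounded above for every $\lambda'>\lambda$. Lemma 9 now gives
$$M(v_n)\le\tfrac12\beta|h-\tilde h|\,j(v_n).\tag{21}$$
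Taking $h=\tilde h$ proves uniqueness, including at $h=0$.

**Existence for $h=0$.** By (21), each $\psi_{v_n}$ converges uniformly as $h\downarrow0$. Equations (4) and (5) pass to the limit. Lemma 10 with $\tilde p=1$ gives, in the limit,
$$|\psi_{v_n}-\log j(v_n)|\le m:=\beta\sup_\Gamma|e|.$$
Hence $0\le L_n\le2\log(1+\ell_n)+4m=o(\ell_n)$. ∎

## 8. Proof of Theorem 3

**Construction.** On the real line define
$$\mathfrak b=\kappa^2\frac{\Phi\,p^{[3]}}{\Phi^{[2]}p^-},\qquad\tilde{\mathfrak b}=\kappa^{-2}\frac{\Phi\,p^{[-3]}}{\Phi^{[-2]}p^+}.$$
By (14),
$$1+\mathfrak b=\frac{\kappa\,t^+p^+}{\Phi^{[2]}p^-},\qquad1+\tilde{\mathfrak b}=\frac{t^-p^-}{\kappa\,\Phi^{[-2]}p^+}.$$
The product of these two functions is $e^{A_1}=1+\eta_1$.

Put $a_1=B^+/\kappa$ and $a_3=B^{[3]}/\kappa^3$, where $B=q/p$. By Theorem 1 and (17), $|a_3|\le\kappa^{-2}<\kappa^{-1}\le|a_1|<1$. By (18),
$$\Big|\frac{\mathfrak b}{1+\mathfrak b}\Big|=\frac{1-|a_1|^2}{|1-a_3\bar a_1|}<1,\qquad\Big|\frac{\tilde{\mathfrak b}}{1+\tilde{\mathfrak b}}\Big|=\Big|\frac{a_3}{a_1}\Big|\,\Big|\frac{\mathfrak b}{1+\mathfrak b}\Big|<1.$$
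Thus $\operatorname{Re}\mathfrak b,\operatorname{Re}\tilde{\mathfrak b}>-\frac12$.

**The equations.** We now know that $\log p$ is holomorphic for $\gamma/2\le\operatorname{Im}z<\pi$, and that $\log t$ is holomorphic on $S_1$. Their derivatives decay exponentially along horizontal lines. This gives the $L^2$ conditions and justifies Klümper's computation [9], which runs as follows.

Take Fourier transforms of derivatives and divide by $-ik$. Put $X=e^{\gamma k/2}$ and $\Pi=e^{\pi k}$. Write $e^{ky}\mathsf p$ and $e^{ky}\mathsf t$ for the transforms of $\log p(\cdot+iy)$ and $\log t(\cdot+iy)$, and $\phi_j$ for that of $\log\Phi^{[j]}$. Using the period $i\pi$ of $p$,
$$\begin{aligned}\log\mathfrak b&\mapsto(X^3-\Pi/X)\mathsf p+\phi_0-\phi_2,&\operatorname{Log}(1+\mathfrak b)&\mapsto X\mathsf t+(X-\Pi/X)\mathsf p-\phi_2,\\ \log\tilde{\mathfrak b}&\mapsto(\Pi/X^3-X)\mathsf p+\phi_0-\phi_{-2},&\operatorname{Log}(1+\tilde{\mathfrak b})&\mapsto\mathsf t/X-(X-\Pi/X)\mathsf p-\phi_{-2}.\end{aligned}$$
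Since $\hat R=(X^4-\Pi)/((1+X^2)(X^2-\Pi))$, both $\mathsf p$ and $\mathsf t$ cancel in (6).

We have $\phi_0=\tau_{v_0}$ and $\phi_{\pm2}=e^{\pm k(\gamma-\pi/2)}\tau_{w_0}$. By (20), the remaining terms are
$$\phi_0-\phi_{\pm2}+\hat R\,(\phi_{\pm2}-X^{\pm2}\phi_{\mp2})=-\mathsf a/\cosh(\gamma k/2).$$
This is the transform of $-4\pi\beta J\sin\gamma\;s$. The constants in (6) agree because $1-\hat R(0)=\pi/(2(\pi-\gamma))$.

**Uniqueness.** Define $F:\mathbb C\to\mathbb C$ by
$$F(y)=\begin{cases}\operatorname{Log}(1+e^y),&\operatorname{Re}e^y\ge-\frac12,\\ \overline{\operatorname{Log}(-e^y)},&\operatorname{Re}e^y\le-\frac12.\end{cases}$$
The two formulas agree on the common boundary. Each has derivative of norm at most one on its region. So $F$ is $1$-Lipschitz on $\mathbb C$.

The $2\times2$ matrix multiplier in (6) has rank one, and its norm is
$$2\cosh(\gamma k)\hat R(k)\le\frac{\cosh(\gamma k)\,e^{-\gamma|k|/2}}{\cosh(\gamma k/2)}<1\qquad(k\ne0).$$
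Take the difference of the pairs $(\log\mathfrak b,\log\tilde{\mathfrak b})$ for two solutions. If it were nonzero, Plancherel's theorem would make its $L^2$ norm strictly smaller than itself. ∎

## 9. Proof of Theorem 4

### Part (a)

Here $0<\gamma<\pi$. We need that $\varepsilon$ is smooth, even and increasing on $\mathbb R_+$, with limit $h$ and one simple positive zero $Q_F$. For $\gamma<\pi/2$ this is proved in [1, Theorems 1 and 2(ii)].

For $\gamma\ge\pi/2$, the kernel $-K_\gamma$ is nonnegative, even and nonincreasing on $\mathbb R_+$. Convolution preserves this class of functions. Iterating (7) therefore shows that $\varepsilon-(h-2e)$ is nonpositive, even and nondecreasing on $\mathbb R_+$. Also $h-2e(0)<0$ and $e'<0$ on $(0,\infty)$, and (7) gives $\varepsilon(\infty)=h$. The required properties follow.

**Reduction to one real equation.** Put $p_0=\exp(-i\beta J\sin\gamma\,\coth z)$. Then $p_0^*=1/p_0$, and $p_0^+(p_0^*)^-=\Phi$ by (1). Let $g=\log|p/p_0|^2$. It is harmonic for $\gamma/2\le\operatorname{Im}z<\pi$ and bounded on $\Sigma$. Define bounded real functions $\varepsilon_T$ and $\mathcal L$ on $\mathbb R$ by
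$$e^{-\beta\varepsilon_T}=\frac{|p^-|^2}{(\kappa^2-1)\Phi},\qquad\mathcal L=\log(1+e^{-\beta\varepsilon_T}).$$

By (2), $g(x+i\gamma/2)=\mathcal L(x)+O(\kappa^{-2})$. On the upper boundary line of $\Sigma$ we have $|q|\le|p|$ by Theorem 1. So (2) on $\mathbb R+i\pi/2$ gives $g=O(\kappa^{-2})$ there. The Poisson kernel of a strip of width $\pi/2$ is $K_y$. Therefore, uniformly for $0<y\le\pi/2$,
$$g(x+i\gamma/2+iy)=(K_y*\mathcal L)(x)+O(\kappa^{-1}).\tag{22}$$

This extends to all $0<y<\pi-\gamma/2$. Indeed, for $0<\operatorname{Im}z\le(\pi-\gamma)/2$ we have
$$p(z+i\gamma)\,q(z)\Big(1-\kappa^{-2}\frac{B(z+i\gamma)}{B(z)}\Big)=(1-\kappa^{-2})\,p_0(z+i\gamma)\,p_0^*(z).$$
Here $|B(z)|\ge1$ and $|B(z+i\gamma)|\le\kappa$. So $g(\bar z+i\pi)=-g(z+i\gamma)+O(\kappa^{-1})$. Now use $K_{\pi-y}=-K_y$.

Take $y=\pi-\gamma$ in (22) and insert the result in the definition of $\varepsilon_T$. Then take $y=\gamma/2$ and use (3) and (17). With $F_T(\xi)=T\log(1+e^{-\xi/T})$, we obtain
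$$\varepsilon_T=h-2e+K_\gamma*F_T(\varepsilon_T)+O(T/\kappa),\qquad f=-\frac h2-\int K_{\gamma/2}F_T(\varepsilon_T)+O(T/\kappa).\tag{23}$$
The errors are uniform and exponentially small in $1/T$.

**Expansion.** Put $\mu=T\log(1+e^{-|\varepsilon|/T})$ and $d=\varepsilon_T-\varepsilon$. By the mean value theorem,
$$E:=F_T(\varepsilon_T)-\max(-\varepsilon,0)=\mu-\nu d,$$
where $\nu(x)=(1+e^{\xi/T})^{-1}$ for some $\xi$ between $\varepsilon(x)$ and $\varepsilon_T(x)$. By (7) and (23), $d=K_\gamma*E+O(T/\kappa)$.

The zeros of $\varepsilon$ are simple, so $\|K_y*\mu\|_\infty=O(T^2)$, locally uniformly in $y\in(0,\pi)$. Since $\|K_\gamma\|_1<1$, it follows that $\|d\|_\infty=O(T^2)$. Consequently $|\nu-\mathbf 1_{[-Q_F,Q_F]}|=O(e^{-|\varepsilon|/T})$.

Using the equation for $\rho$,
$$\int K_{\gamma/2}E=\int\rho E+\int_{-Q_F}^{Q_F}\rho\,(K_\gamma*E)=\int\rho\mu+\int\rho\,(\mathbf 1_{[-Q_F,Q_F]}-\nu)\,d+O(T/\kappa).$$
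The last integral is $O(T^3)$. Since $\int_{\mathbb R}\log(1+e^{-|\xi|})\,d\xi=\pi^2/6$,
$$\int\rho\mu=\frac{\pi^2T^2\rho(Q_F)}{3\varepsilon'(Q_F)}+O(T^3)=\frac{\pi T^2}{6v_F}+O(T^3).$$
With (23), this proves the expansion of $f$.

**The roots.** Let $\gamma<\pi/2$ and $p(\lambda+i\gamma/2)=0$. Then $\lambda=x+iy$ with $-\gamma/2<y<0$. The definition of $\Phi$ gives
$$|p(\lambda-i\gamma/2)\,p(\bar\lambda-i\gamma/2)|=(\kappa^2-1)|\Phi(\lambda)|.$$
Take logarithms and apply (22) at the heights $\pi-\gamma\pm y$. This gives
$$h-2\operatorname{Re}e(\lambda)+\tfrac12\big((K_{\gamma-y}+K_{\gamma+y})*F_T(\varepsilon_T)\big)(x)=O(T/\kappa).$$
Replacing $F_T(\varepsilon_T)$ by $\max(-\varepsilon,0)$ changes the left side by $O(T^2)$. It turns the left side into $\operatorname{Re}\varepsilon(\lambda)$, because $\frac12(K_{\gamma-y}+K_{\gamma+y})=\operatorname{Re}K_\gamma(\cdot+iy)$.

### Part (b)

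We make the dilogarithm argument of [20] rigorous. Here $e_0=-4J\log2$, and (4) reads
$$\log\eta_1=-4\pi\beta Js+s*L_2,\qquad\log\eta_n=s*(L_{n-1}+L_{n+1})\quad(n\ge2).$$
Iterate this monotone system starting from $\eta_n=n(n+2)$. The iterates decrease, stay at least $n^2-1$, and are even and nondecreasing in $|x|$. By the uniqueness in Theorem 2, their limit is the solution. So the solution has these properties too.

Write $x=x_\beta+y$ with $e^{\pi x_\beta}=4\pi\beta J$. For $x\ge0$, the function $4\pi\beta Js(x)$ lies between $e^{-\pi y}/2$ and $e^{-\pi y}$, and it tends to $e^{-\pi y}$ as $\beta\to\infty$.

By Helly's theorem, every sequence $\beta\to\infty$ has a subsequence along which all $\eta_n(x_\beta+y)$ converge. Denote the limits again by $\eta_n(y)$ and $L_n(y)$. They are nondecreasing and solve the same system with driving term $-e^{-\pi y}$. In particular they are smooth. For $x\ge0$ we have $L_1\le3\exp(-e^{-\pi y}/2)$, so (5) and dominated convergence give
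$$\frac{e_0-f}{T^2}\to\frac1{2\pi J}\int e^{-\pi y}L_1(y)\,dy.\tag{24}$$

Each of the sequences $c_n=\eta_n(+\infty)$ and $c_n=\eta_{n+1}(-\infty)$ solves $c_n^2=(1+c_{n-1})(1+c_{n+1})$ with $c_0=0$. The sequence $|\log(c_n/(n(n+2)))|$, extended by $0$ at $n=0$, is then convex and bounded. So it vanishes. Hence $\eta_n(+\infty)=\eta_{n+1}(-\infty)=n(n+2)$, while $\eta_1(-\infty)=0$.

Let
$$\mathcal R(\eta)=\int_0^\eta\Big(\frac{\log(1+\xi)}\xi-\frac{\log\xi}{1+\xi}\Big)d\xi,\qquad\text{so that }\mathcal R(\infty)=\frac{\pi^2}3.$$
By telescoping,
$$\sum_{n=1}^m\int\big(L_n(\log\eta_n)'-L_n'\log\eta_n\big)dy=\mathcal R(m(m+2)).$$
Insert the equations on the left. The driving term contributes $2\pi\int e^{-\pi y}L_1$, after integrating by parts. The term $s*L_{n'}$ in the $n$-th equation contributes
$$\int\big(L_{n'}'\,(s*L_n)-L_n'\,(s*L_{n'})\big),$$
which is antisymmetric in $n$ and $n'$. All these terms cancel except the one with $(n,n')=(m,m+1)$, and that one is $O(m^{-1}\log m)$.

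Letting $m\to\infty$ gives $\int e^{-\pi y}L_1=\pi/6$. So the limit in (24) equals $1/(12J)$ along every such subsequence. ∎
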